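\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\proj}{Proj}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\numberwithin{equation}{subsection}

\title{Deformation Theory for Train Tracks and New Prime Fano Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

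\begin{document}

\begin{abstract}
We study the deformations of a class of Gorenstein toric rings defined by train tracks, which generalize the toric degeneration of the type $A$ cluster algebra. We prove that all of these rings are unobstructed and determine their first order deformations. For tracks made of paths and cycles, we show that the general deformation is smooth in codimension six and has class group $\ZZ$.

As an application, we construct smooth Fano fourfolds of Picard number one and anticanonical degrees $29$, $34$, $38$ and $47$, each a linear section of a smooth Fano sixfold of index three. To our knowledge these are new. We also obtain exponentially many families of factorial Fano $n$-folds of Picard number one that are smooth in codimension six.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Unobstructed Degenerations}
A graded ring $R$ with $T^2(R)=0$ lies on a single component of its Hilbert scheme. If $R$ is combinatorial, one can hope to read off from it the geometry of the general member of that component. Christophersen and Ilten \cite{CI} showed that the Stanley-Reisner ring of the dual associahedron has this property, and found unobstructed Stanley-Reisner degenerations of Fano threefolds. Ilten, N\'ajera Ch\'avez and Treffinger \cite{INCT} extended the vanishing of $T^2$ to all skew-symmetric cluster complexes of finite type, and recovered cluster algebras by deforming these complexes. In \cite{INCT2} they deform $\tau$-tilting complexes to obtain cluster-like algebras.

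The Fano threefolds and Grassmannians that appear in these works were known beforehand. We use unobstructedness to prove that varieties exist. Our target is the class of \emph{prime} Fano manifolds, those of Picard number one. They are classified in dimension three but not in dimension four, where most known examples are weighted complete intersections or zero loci of homogeneous bundles \cite{Kuechle}.

\subsection{Unobstructed Train Tracks}
A \emph{track} $\tau$ is a simple graph with free ends in which each vertex, or \emph{switch}, has two edges on one side and two on the other. We require that a train cannot run in a closed loop; see Definition \ref{defn:track}. The non-negative integer edge weights that balance at every switch form a semigroup. Its semigroup ring $R_\tau$ is standard graded and Gorenstein. For a straight chain of $n$ switches, it is a toric degeneration of a linear section of $\Gr(2,n+3)$, whose coordinate ring is a cluster algebra of type $A_n$.

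Let $2r$ be the number of ends of $\tau$. For a switch $v$, let $R_v$ be the ring of those weights that vanish around $v$, and let $\omega_v$ be its canonical module.

\begin{thm}[Theorem \ref{thm:unobstructed}]
For every track $\tau$ we have $T^2(R_\tau)=T^3(R_\tau)=0$ and $T^1(R_\tau)\cong\bigoplus_v\omega_v(r)$.
\end{thm}

When $\tau$ can be oriented consistently, $R_\tau$ is the ring of a flow polytope. These polytopes have triangulations governed by the $\tau$-tilting theory of gentle algebras \cite{gentle}, which links them to the complexes of \cite{INCT,INCT2}.

\subsection{Smoothings}
We call a track \emph{thin} if it has at least four switches and, after its ends are removed, is a disjoint union of paths and of cycles of length at least four. Our main result is the following.

\begin{thm}[Theorem \ref{thm:main}]
Let $\tau$ be a thin track with $n$ switches, and let $Y$ be a general deformation of $\proj R_\tau$. The singular locus of $Y$ has codimension at least seven. A general linear section $X$ of $Y$ of dimension $m\geq3$ satisfies
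\[
\Cl(X)=\ZZ H,\qquad K_X=(n-m-1)H,
\]
where $H$ is the hyperplane class.
\end{thm}

The closest earlier work is that of Altmann and van Straten \cite{AvS1,AvS2}. They prove vanishing results for obstructions of Gorenstein toric singularities, and use them to smooth toric varieties of flow polytopes in codimension three. That suffices to construct threefolds. Calabi-Yau threefolds have also been obtained by smoothing nodal sections of toric varieties in \cite{BCKS,BK,Miura}. The idea of lowering the rank of the class group by smoothing nodes comes from these works. To reach Fano manifolds of dimension four to six, we need the module structure of $T^1$ and control of singularities that are not complete intersections.

\subsection{Applications}
For $n\leq m\leq6$, the section $X$ is a prime Fano manifold.

\begin{cor}[Corollary \ref{cor:fano}]\label{cor:intro}
There are smooth Fano fourfolds $X$ with $\Pic(X)=\ZZ K_X$ and
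\[
\big(K_X^4,\ h^0(-K_X)\big)=(29,12),\quad(34,13),\quad(38,14),\quad(47,16).
\]
Each is a linear section of a smooth prime Fano sixfold of index three. Altogether, connected thin tracks give at least $69$ deformation families of prime Fano manifolds of dimensions four, five and six.
\end{cor}

These four degrees do not occur in K\"uchle's list \cite{Kuechle}, and we know of no earlier construction of such fourfolds. Calabi-Yau threefolds of Picard number one and degrees $29$, $34$ and $47$ were known; see \cite{BK,Kapustka}. The degree $38$ comes from a track that cannot be oriented. Some of the $69$ families are classical, such as linear sections of Grassmannians, and we have not compared the rest of them systematically with the literature.

Our method does not give smoothness above dimension six, because the seven-dimensional cone over $\Gr(2,5)$ is rigid. In higher dimensions we obtain the following.

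\begin{cor}[Corollary \ref{cor:exp}]
For each $n\geq4$, consider the Fano $n$-folds $X$ with Gorenstein canonical singularities that are smooth in codimension six and have $\Cl(X)=\ZZ K_X$. Their degrees $(-K_X)^n$ take at least $2^{n/4-1}$ values.
\end{cor}

Finally, the four fourfolds of Corollary \ref{cor:intro} degenerate to Stanley-Reisner schemes of cones over spheres (Corollary \ref{cor:SR}), just as the threefolds of \cite{CI} do.

\subsection{Organization}
In \S\ref{sec:prelim} we collect the results that we quote and define tracks. In \S\ref{sec:cotan} we describe the singularities of $R_\tau$ and compute its cotangent cohomology. In \S\ref{sec:hilb} we study the universal family over the Hilbert scheme and prove the main theorem. In \S\ref{sec:degrees} we compute degrees and deduce the applications.

\subsection{An Example: Circular Complexes}\label{ex:intro}
Take four switches in a cycle. At each switch, put the two edges of the cycle on one side and two ends on the other. The ring $R_\tau$ has $16$ generators, four for each edge of the cycle. They form $2\times2$ matrices $M_1,\ldots,M_4$, and after a choice of signs $Z=\proj R_\tau\subset\PP^{15}$ is the closure of the locus
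\[
\operatorname{rank}M_i=1,\qquad M_iM_{i+1}=0\qquad(i\in\ZZ/4).
\]
This toric sevenfold has degree $34$, index four and class group of rank five. It is singular along the four fourfolds $M_i=M_{i+1}=0$.

By Theorem \ref{thm:main}, a general deformation of $Z$ has at most isolated singularities and has class group $\ZZ$. Its general linear sections are a smooth sixfold of index three, a fivefold of index two, a fourfold of index one, and a Calabi-Yau threefold, all of degree $34$.

\section{Preliminaries}\label{sec:prelim}
We work over $\CC$. Germs are analytic.

\subsection{Cotangent Cohomology and Hilbert Schemes}\label{sec:cot}
For a finitely generated algebra $R$ with cotangent complex $\mathbb L$, we set $T^i(R)=\Ext^i_R(\mathbb L,R)$. Let $R=\CC[z_1,\ldots,z_N]/I$ be standard graded. The homogeneous ideals with the same Hilbert function as $I$ are parametrized by a projective Hilbert scheme \cite{HS}. Its tangent space at $I$ is $\Hom(I,R)_0$, which surjects onto $T^1(R)_0$, and its obstructions lie in $T^2(R)_0$. See \cite{Hartshorne} for details.

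\subsection{Toric Rings}\label{sec:toric}
Let $M$ be a lattice and $\sigma\subset M_\RR$ a pointed rational cone of full dimension. The ring $R=\CC[\sigma\cap M]$ is Cohen-Macaulay with rational singularities. Its canonical module is spanned by the interior lattice points of $\sigma$. If $R_e$ runs over the rings of the facets of $\sigma$, there is an exact sequence
\begin{equation}\label{eq:residue}
0\to\Omega_R^{**}\to M\otimes R\to\bigoplus_eR_e,
\end{equation}
whose last map is given by the primitive facet normals \cite[Theorem 8.1.4]{CLS}.

\subsection{Pfaffians and Class Groups}
We will use the following two theorems.

\begin{thm}[\cite{BE}]\label{thm:BE}
A Gorenstein ideal of codimension three with five minimal generators in a regular local ring is generated by the $4\times4$ Pfaffians of a skew-symmetric $5\times5$ matrix with entries in the maximal ideal.
\end{thm}

\begin{thm}[\cite{RS}]\label{thm:RS}
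Let $Y\subset\PP^{N-1}$ be a normal projective variety of dimension at least four, and $X$ a general hyperplane section. Then restriction $\Cl(Y)\to\Cl(X)$ is an isomorphism.
\end{thm}

\subsection{Tracks}
Consider a finite graph with vertex set $V$, whose elements we call \emph{switches}, and edge set $E$. Each edge is either \emph{internal}, joining two distinct switches, or an \emph{end}, attached to only one switch. Suppose that each switch meets four edges, divided into two \emph{sides} of two edges each. A \emph{train path} is a walk which, at every switch it visits, arrives on one side and leaves on the other. A \emph{route} is a train path from an end to an end.

\begin{defn}\label{defn:track}
Such a graph is a \emph{track} if no two edges join the same pair of switches and there is no closed train path. It is \emph{thin} if moreover $\#V\geq4$, each switch meets at most two internal edges, and there is no cycle of length three.
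\end{defn}

In a track every train path is finite, since it cannot repeat a directed edge. Write $n=\#V$, and let $2r$ be the number of ends, so that $\#E=2n+r$. For $v\in V$, let $s_v\in\ZZ^E$ equal $1$ on one side of $v$, $-1$ on the other side, and $0$ elsewhere. Set
\[
M=\{x\in\ZZ^E\mid s_v\cdot x=0\ \text{for all }v\},\qquad
\sigma=M_\RR\cap\RR^E_{\geq0},\qquad R_\tau=\CC[\sigma\cap M].
\]
We grade $R_\tau$ by letting $\deg x$ be half the total weight of the ends. Counting how often a route uses each edge gives an element of $\sigma\cap M$ of degree one. The vector $\one=(1,\ldots,1)$ lies in $M$ and has degree $r$.

\begin{ex}\label{ex:gr}
Place $n$ switches in a row, each with a left and a right side, and join the right side of each to the left side of the next. Label the left ends $u_0,\ldots,u_n$ and the right ends $w_2,\ldots,w_{n+2}$ from left to right. The routes are the pairs $u_iw_j$ with $i<j$. These monomials are the leading terms of all but two of the Pl\"ucker coordinates $u_iw_j-u_jw_i$ on $\Gr(2,n+3)$. A polynomial ring in two variables over $R_\tau$ is thus the usual toric degeneration of this Grassmannian \cite[Chapter 11]{Sturmfels}.
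\end{ex}

\section{Cotangent Cohomology for Train Tracks}\label{sec:cotan}
Throughout this section $\tau$ is a track and $R=R_\tau$.

\subsection{Faces and Singularities}
For $x\in\sigma$, let $E(x)$ be the set of edges of weight zero. Let $V(x)$ be the set of switches all of whose edges lie in $E(x)$.

\begin{lemma}\label{lemma:faces}
\begin{enumerate}
\item Every element of $\sigma\cap M$ is a sum of routes.
\item If $F$ is a single edge, or the set of four edges at a switch, then $F=E(x)$ for some $x\in\sigma$.
\item For every $x\in\sigma$, the coordinate projection and the vectors $s_v$ give an exact sequence
\[
M\to\ZZ^{E(x)}\to\ZZ^{V(x)}\to0.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), replace each edge $e$ by $x_e$ parallel strands, and at each switch match the strands on the two sides. The strands join up into train paths, none of which is closed.

For (2), take an edge $f\notin F$ and extend it in both directions to a train path. At each switch that we reach there are two continuations, and at most one of them lies in $F$. Hence $f$ lies on a route avoiding $F$. Let $x$ be the sum of these routes over all $f$.

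For (3), note that an edge of positive weight extends to a route with positive weight on all its edges. Every switch outside $V(x)$ is therefore connected to an end through edges of positive weight. We may thus list these switches as $v_1,\ldots,v_k$ and choose edges $e_1,\ldots,e_k\notin E(x)$ such that $e_i$ is either an end at $v_i$ or joins $v_i$ to some $v_j$ with $j<i$. The matrix $\big((s_{v_i})_{e_j}\big)$ is triangular with diagonal entries $\pm1$.

Now let $y\in\ZZ^{E(x)}$ satisfy the equations at $V(x)$. By solving for the weights of $e_1,\ldots,e_k$, we extend $y$ to an element of $M$. This gives exactness in the middle. The same triangular matrix for $x=\one$ shows that $\ZZ^E\to\ZZ^V$ is surjective. Since $s_v$ is supported on $E(x)$ for $v\in V(x)$, exactness on the right follows.
\end{proof}

It follows that $R$ is standard graded of dimension $n+r$. The facets of $\sigma$ correspond to the edges, with the coordinates $x_e$ as primitive normals. Each of these takes the value $1$ on $\one$, so $R$ is Gorenstein with $\omega_R\cong R(-r)$. The face containing $x$ in its relative interior has codimension $\#E(x)-\#V(x)$. In particular, the face where the four edges at a switch $v$ vanish has codimension three. We write $R_v$ for its ring and $\omega_v$ for the canonical module of $R_v$.

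We say that $v$ \emph{vanishes} at $z\in\spec R$ if $z\in\spec R_v$. For $W\subseteq V$, let $\tau|_W$ be the track formed by the switches in $W$ and the edges that meet them.

\begin{lemma}\label{lemma:local}
Let $W$ be the set of switches vanishing at $z$. Up to a smooth factor, the germ of $\spec R$ at $z$ is the germ of $\spec R_{\tau|_W}$ at the origin.
\begin{enumerate}
\item If $W$ is empty, this germ is smooth. If $W$ is one switch or two non-adjacent switches, it is a threefold node or a product of two such nodes.
\item If $W$ consists of two adjacent switches, it is Gorenstein of codimension three in $\CC^8$, with ideal generated by the five $2\times2$ minors of
\begin{equation}\label{eq:ladder}
\begin{pmatrix}z_{11}&z_{12}&x_1\\z_{21}&z_{22}&x_2\\y_1&y_2&*\end{pmatrix}
\end{equation}
that do not involve $*$.
\item The locus where $\#W\geq2$ has codimension at least five. If $\tau$ is thin, the locus where $\#W\geq3$ has codimension at least seven.
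\end{enumerate}
\end{lemma}
\begin{proof}
Let $z$ lie in the torus orbit of the face with relative interior point $x$, so that $W=V(x)$. Transversally to this orbit, $\spec R$ is given by the non-negative elements in the image of $M\to\ZZ^{E(x)}$. By Lemma \ref{lemma:faces}(3), these form the product of the semigroup of $\tau|_W$ with a free semigroup. This proves the first claim and (1).

In case (2) there are eight routes: four routes $z_{ij}$ through the common edge, and two more at each switch. They satisfy the five relations. The ring is Gorenstein of dimension five with $r=3$, so its $h$-vector is $(1,3,1)$. Its ideal is therefore generated by five quadrics.

For (3), suppose that $\tau|_W$ has $k$ switches and $j$ internal edges. The orbit of $z$ has codimension at least $\dim R_{\tau|_W}=3k-j$. We have $j\leq\binom k2$, and also $j<2k$ since $\tau|_W$ has an end. Thus $3k-j\geq5$ for $k\geq2$. If $\tau$ is thin, then $j\leq2$ for $k=3$ and $j\leq k$ in general. Thus $3k-j\geq7$ for $k\geq3$.
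\end{proof}

\subsection{Unobstructedness}
\begin{thm}\label{thm:unobstructed}
We have $T^2(R)=T^3(R)=0$, and there is an isomorphism of graded $R$-modules
\[
T^1(R)\cong\bigoplus_{v\in V}\omega_v(r).
\]
\end{thm}
\begin{proof}
Write $\Omega=\Omega_R^{**}$. By Lemma \ref{lemma:local}, outside a closed set of codimension at least five, $\spec R$ is smooth or has transversal threefold nodes. At such a node the module of K\"ahler differentials has projective dimension one and depth two, so it is reflexive. The map $\mathbb L\to\Omega$ is thus a quasi-isomorphism outside this closed set.

The cone $C$ of this map has cohomology in non-positive degrees, supported in codimension at least five. Since $R$ is Cohen-Macaulay, $\Ext^i(C,R)=0$ for $i\leq4$. Hence
\[
T^i(R)\cong\Ext^i(\Omega,R)\qquad\text{for }i\leq3.
\]

Using the vectors $s_v$ and the quotient maps $R_e\to R_v$, we continue \eqref{eq:residue} to a sequence
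\begin{equation}\label{eq:resolution}
0\to\Omega\to M\otimes R\to\bigoplus_{e\in E}R_e\to\bigoplus_{v\in V}R_v\to0.
\end{equation}
In degree $x\in\sigma\cap M$, its last three terms are $M_\CC\to\CC^{E(x)}\to\CC^{V(x)}$. By Lemma \ref{lemma:faces}(3), the sequence is exact.

Each $R_e$ is Cohen-Macaulay of codimension one, so $\Ext^j(R_e,R)=0$ for $j\neq1$. Splitting \eqref{eq:resolution} into short exact sequences, we obtain
\[
\Ext^i(\Omega,R)\cong\bigoplus_v\Ext^{i+2}(R_v,R)\qquad\text{for }i\geq1.
\]
Each $R_v$ is Cohen-Macaulay of codimension three, and $R\cong\omega_R(r)$. The right hand side is therefore $\bigoplus_v\omega_v(r)$ for $i=1$, and zero for $i>1$.
\end{proof}

\subsection{First Order Deformations}
Only the degree zero part of $T^1(R)$ is seen by the Hilbert scheme. For thin tracks, this part is large enough to control the singularities.

\begin{prop}\label{prop:generation}
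If the switch $v$ meets $k$ internal edges, then $\omega_v(r)$ is generated in degrees at most $k-2$. In particular, if $\tau$ is thin, then
\[
T^1(R)_0\to T^1(R)\otimes\CC(z)
\]
is surjective for every point $z\neq0$ of $\spec R$.
\end{prop}
\begin{proof}
By Lemma \ref{lemma:faces}(2), the module $\omega_v$ is spanned by those $x\in M$ that are zero on the edges at $v$ and positive on all other edges. Fix such an $x$.

Form a graph $\tau'$ by deleting $v$ and its $4-k$ ends. Each of the $k$ internal edges at $v$ becomes a \emph{new end} at a neighbor of $v$; move this end to the opposite side of that neighbor. Give the new ends weight $1$, and give every other edge $e$ weight $x_e-1\geq0$. These weights balance at every switch of $\tau'$, because $x-\one\in M$ has weight $-1$ on the edges that were moved. Although the sides of $\tau'$ may have unequal sizes, it has no closed train path. As in Lemma \ref{lemma:faces}(1), the weights decompose into routes.

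Let $x''$ be the sum of the routes that use no new end. These are routes of $\tau$ avoiding $v$, and $x'=x-x''$ is still positive away from $v$. Thus the element $x$ of $\omega_v$ is a multiple of the element $x'$. Each remaining route starts or finishes at a new end, so together they put weight at most $k$ on the old ends. Hence
\[
2\deg x'\leq\big(2r-(4-k)\big)+k,
\]
that is, $\deg x'-r\leq k-2$.

If $\tau$ is thin, Theorem \ref{thm:unobstructed} now shows that $T^1(R)$ is generated in non-positive degrees. Multiplying the generators by powers of a linear form that is non-zero at $z$ proves the last claim.
\end{proof}

\begin{ex}[Continuation of \S\ref{ex:intro}]
For the track of circular complexes, $r=4$. An element of $\omega_v$ has weight at least two on each of the two internal edges away from $v$, and its degree is the sum of these two weights. In degree four, the only freedom is to write $4$ as a sum of two positive weights on the ends of the switch opposite to $v$. Thus $T^1(R)$ vanishes in negative degrees, and $\dim T^1(R)_0=4\cdot3=12$.
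\end{ex}

\section{Train Tracks and Hilbert Schemes}\label{sec:hilb}
\subsection{The General Deformation}
Let $\tau$ be a thin track, $R=R_\tau$, and $Z=\proj R\subset\PP^{N-1}$ with $N=\dim R_1$. Each switch has at least two ends, so $r\geq n$ and $\dim Z=n+r-1\geq7$.

By Theorem \ref{thm:unobstructed}, the ring $R$ defines a smooth point $0$ of the Hilbert scheme of \S\ref{sec:cot}. Let $B$ be a smooth irreducible open neighborhood of this point, and let $\cC\subset\CC^N\times B$ be the universal family of affine cones. We write $Y_b\subset\PP^{N-1}$ for the projectivized fiber over $b$.

\begin{thm}\label{thm:main}
For general $b\in B$, the variety $Y=Y_b$ is normal and arithmetically Gorenstein, and its singular locus has codimension at least seven. A general linear section $X$ of $Y$ of dimension $m\geq3$ has Gorenstein canonical singularities and satisfies
\[
\Cl(X)=\ZZ H,\qquad K_X=(n-m-1)H,\qquad H^m=\deg Z.
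\]
If $m\leq6$, then $X$ is smooth.
\end{thm}

We prove this after two lemmas. The first describes the total space $\cC$. The second computes the Picard group of a nodal threefold in $Z$.

\begin{lemma}\label{lemma:total}
Let $z\in\spec R$ be a point at which at most two switches vanish. The germ of $\cC$ at $(z,0)$ is either smooth, or the product of a smooth germ with the affine cone over $\Gr(2,5)$.
\end{lemma}
\begin{proof}
Let $k$ be the number of switches vanishing at $z$. Since $n\geq4$, we have $z\neq0$. By Proposition \ref{prop:generation}, the Kodaira-Spencer map induces a surjection
\[
\kappa:T_0B\to T^1(R)\otimes\CC(z).
\]
By Theorem \ref{thm:unobstructed}, the target has dimension at least $k$. Embed the germ of $\spec R$ at $z$ in a smooth germ $U$ using the equations of Lemma \ref{lemma:local}, and lift this to an embedding of the germ of $\cC$ in $U\times B$.

In case (1) of that lemma, the fiber is a complete intersection of $k$ equations without linear terms. By flatness, $\cC$ is cut out by lifts of these equations. The map $\kappa$ is given by their derivatives along $B$. Its surjectivity means that their differentials are independent, so $\cC$ is smooth.

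In case (2), flatness shows that $\cC$ is Gorenstein of codimension three in $U\times B$, with five minimal generators. By Theorem \ref{thm:BE} there is a map of germs
\[
\Phi:U\times B\to\big(\textstyle\bigwedge^2\CC^5,0\big)
\]
such that $\cC$ is the preimage of the cone over $\Gr(2,5)$. It suffices to show that $d\Phi$ has rank ten.

Let $\phi=\Phi|_U$. The five minors of \eqref{eq:ladder} are quadrics in the linear parts of the entries of $\phi$. Their partial derivatives span all eight variables, so $d\phi$ has rank at least eight.

Perturbing the entries of $\phi$ gives flat first order deformations, since the syzygies of the Pfaffians lift. This defines an $\mathcal O_U$-linear map from $\bigwedge^2\CC^5\otimes\mathcal O_U$ to $T^1$ of the germ. The map kills the partial derivatives of $\phi$, which come from coordinate changes. Hence $\kappa$ factors as
\[
T_0B\xrightarrow{\,d\Phi\,}\operatorname{coker}(d\phi)\to T^1(R)\otimes\CC(z).
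\]
Since $\kappa$ has rank at least two, $d\Phi$ has rank at least $8+2=10$.
\end{proof}

\begin{lemma}\label{lemma:pic}
A general three-dimensional linear section $X_0$ of $Z$ has only nodes as singularities, and $\Pic(X_0)=\ZZ H$.
\end{lemma}
\begin{proof}
A general linear space of the given codimension meets each $\proj R_v$ transversally, in a non-empty finite subset of its open torus orbit. By Lemma \ref{lemma:local} and Bertini's theorem, these points are nodes and $X_0$ is smooth elsewhere.

The group $\Cl(Z)$ is generated by the toric divisors $D_e$ for $e\in E$. By Theorem \ref{thm:RS}, every divisor class on $X_0$ is the restriction of some $D=\sum a_eD_e$. Consider a node on $\proj R_v$. By transversality, $X_0$ projects isomorphically onto the factor $\spec R_{\tau|_{\{v\}}}$ near this point. The local class group is $\ZZ$. The two divisors from one side of $v$ have class $1$, and those from the other side have class $-1$. The local class of $D$ is therefore $\pm s_v\cdot a$.

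If $D|_{X_0}$ is Cartier, it follows that $s_v\cdot a=0$ for all $v$, so $a\in M$. Then $D$ is the divisor of a Laurent monomial in the generators of $R$, and $D\sim(\deg a)H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Sigma$ be a component of the singular locus of $\cC$ that dominates $B$. It is closed and invariant under scaling, so it contains $\{0\}\times B$. Suppose that its codimension in $\cC$ is at most six. Then its fiber over $0\in B$ has codimension at most six in $\spec R$. By Lemma \ref{lemma:local}(3), this fiber contains a point at which at most two switches vanish. This contradicts Lemma \ref{lemma:total}, since the cone over $\Gr(2,5)$ has dimension seven and an isolated singularity.

Every such $\Sigma$ thus has codimension at least seven. Applying generic smoothness to the regular locus of $\cC$, we conclude that the singular locus of $Y$ has codimension at least seven.

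The Gorenstein property is open in flat families, and so is that of having rational singularities \cite{Elkik}. The coordinate ring of $Y$ therefore has both properties. It has the same Hilbert series as $R$, so $K_Y=-rH$. Since $\dim Y=n+r-1$, adjunction and Bertini's theorem give all claims except the one about $\Cl(X)$.

By Theorem \ref{thm:RS}, it suffices to prove that claim for $m=3$. The pairs $(b,\Lambda)$ for which the linear section $Y_b\cap\Lambda$ is a smooth threefold form a dense open subset of the product of $B$ with a Grassmannian. This subset is connected. Moreover, $\Pic=H^2(-,\ZZ)$ for each of these threefolds and for $X_0$, because they are arithmetically Cohen-Macaulay and so have $H^1(\mathcal O)=H^2(\mathcal O)=0$. It is thus enough to treat one such pair.

Fix a general $\Lambda$ and a general $b$ close to $0$. Then $X=Y_b\cap\Lambda$ is a smoothing of the nodal threefold $X_0=Z\cap\Lambda$. Up to homotopy, $X_0$ is obtained from $X$ by attaching a $4$-cell along each vanishing $3$-sphere. By Lemma \ref{lemma:pic}, we obtain $H^2(X,\ZZ)=H^2(X_0,\ZZ)=\ZZ H$.
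\end{proof}

\subsection{Connection to Stanley-Reisner Schemes}
Call a switch with two internal edges a \emph{fold} if they lie on the same side, and \emph{straight} otherwise. A cycle in a thin track must have at least one fold, as otherwise it would be a closed train path. Conversely, any sequence of folds and straight switches along a path gives a track, and so does any such sequence along a cycle of length at least three that includes a fold.

\begin{cor}\label{cor:SR}
Suppose that each cycle of the thin track $\tau$ has at least two folds. Then there is a simplicial $n$-polytope with boundary complex $\K$ such that, for $m\geq n-1$, the varieties $X$ of Theorem \ref{thm:main} degenerate to $\proj S_\K[t_1,\ldots,t_{m-n+1}]$. Here $S_\K$ is the Stanley-Reisner ring of $\K$.
\end{cor}
\begin{proof}
By the hypothesis, no route uses an edge twice. The polytope $P=\{x\in\sigma\mid\deg x=1\}$ is thus a lattice polytope cut out of the unit cube by linear equations. All its pulling triangulations are then unimodular \cite{OH}.

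Write $\one$ as a sum of $r$ routes. Each facet of $P$ contains all but one of them, so they span a special simplex in the sense of \cite{Ath}. By \cite[\S3]{Ath}, pulling these vertices first gives the join of this simplex with the boundary $\K$ of a simplicial $n$-polytope. Hence $S_\K[t_1,\ldots,t_r]$ is a Gr\"obner degeneration of $R$ \cite[Chapter 8]{Sturmfels}. It lies on the unique component of the Hilbert scheme containing $R$. Since the $t_i$ form a regular sequence, we may pass to linear sections.
\end{proof}

\section{Degrees and Fano Manifolds}\label{sec:degrees}
\subsection{Transfer Matrices}
Define operators $S$ and $F$ on the vector space with basis $\phi_0,\phi_1,\ldots$ by
\begin{equation}\label{eq:operators}
S\phi_k=\phi_0+\cdots+\phi_{k+1},\qquad F\phi_k=(k+1)\phi_0+\phi_1.
\end{equation}
Let $A_a$ be the matrix of $FS^a$ on the span of $\phi_0,\phi_1$. The matrices $A_0,\ldots,A_5$ are
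\[
\left(\begin{smallmatrix}1&2\\1&1\end{smallmatrix}\right),\quad
\left(\begin{smallmatrix}3&6\\2&3\end{smallmatrix}\right),\quad
\left(\begin{smallmatrix}9&19\\5&9\end{smallmatrix}\right),\quad
\left(\begin{smallmatrix}28&62\\14&28\end{smallmatrix}\right),\quad
\left(\begin{smallmatrix}90&207\\42&90\end{smallmatrix}\right),\quad
\left(\begin{smallmatrix}297&704\\132&297\end{smallmatrix}\right).
\]
Let $C(a_1,\ldots,a_k)$ be the cycle with $k$ folds, the $i$th of which is followed by $a_i$ straight switches. Let $P(a_1,\ldots,a_k)$ be the path with the same sequence of switches and one further fold at its end. Here we regard each terminal switch of a path as a fold, by treating the end on the same side as its internal edge as a second internal edge.

\begin{prop}\label{prop:degree}
Let $A=A_{a_1}\cdots A_{a_k}$. The degree of $\proj R_\tau$ is the trace of $A$ for $\tau=C(a_1,\ldots,a_k)$, and the sum of the entries of $A$ for $\tau=P(a_1,\ldots,a_k)$.
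\end{prop}
\begin{proof}
From the leading term of the Hilbert series, the degree is $\int_\sigma e^{-\deg x}\,dx$, with the measure normalized by $M$. As coordinates on $M$ we take the weights of the internal edges and of one end at each switch.

Consider a switch whose internal edges have weights $x,y$ and whose ends have weights $p,q$. Its equation is $x+p=y+q$ if it is straight, and $x+y=p+q$ if it is a fold. Integrating $e^{-(p+q)/2}$ over $p$ gives, respectively, the kernels
\[
e^{-|x-y|/2}\qquad\text{and}\qquad(x+y)e^{-(x+y)/2}.
\]
On the functions $\phi_k(x)=x^ke^{-x/2}/k!$ on $\RR_{\geq0}$, these kernels act by \eqref{eq:operators}.

For a cycle, the integral is the trace of the product of these operators. This product has image in the span of $\phi_0,\phi_1$, so its trace is that of $A$. For a path, each of the two ends treated as internal contributes a factor $\phi_0$. The claim follows from $F\phi_0=\phi_0+\phi_1$ and $\int\phi_0\phi_k=1$.
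\end{proof}

Table \ref{table:degrees} lists the resulting degrees for all connected thin tracks with at most six switches.

\begin{table}[ht]
\[
\begin{array}{c|l|l}
n&\text{paths}&\text{cycles}\\\hline
4&29,\ 33,\ 42&34,\ 38,\ 42,\ 47,\ 56\\\hline
5&70,\ 78,\ 80,\ 90,\ 98,\ 132&82,\ 92,\ 102,\ 112,\ 122,\ 146,\ 180\\\hline
6&169,\ 189,\ 193,\ 213,\ 221,&198,\ 222,\ 246,\ 250,\ 270,\ 271,\\
&229,\ 238,\ 266,\ 306,\ 429&299,\ 348,\ 352,\ 376,\ 471,\ 594
\end{array}
\]
\caption{Degrees of connected thin tracks with $n$ switches}\label{table:degrees}
\end{table}

\subsection{Prime Fano Manifolds}
\begin{cor}\label{cor:fano}
Let $d$ be an entry in row $n$ of Table \ref{table:degrees}, and let $n\leq m\leq6$. There is a smooth Fano $m$-fold $X$ with $\Pic(X)=\ZZ H$, with $H$ very ample, of index $m-n+1$ and degree $H^m=d$. These manifolds lie in $69$ distinct deformation families. For $m=n=4$ they include the following:
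\[
\begin{array}{c|cccc}
\tau&P(0,0,0)&C(0,0,0,0)&C(0,0,1)&C(0,2)\\\hline
K_X^4&29&34&38&47\\
h^0(-K_X)&12&13&14&16\\
K_X^2\cdot c_2(X)&74&76&80&86
\end{array}
\]
\end{cor}
\begin{proof}
Existence follows from Theorem \ref{thm:main} and Proposition \ref{prop:degree}. The three rows of Table \ref{table:degrees} contain $7$, $13$ and $22$ distinct numbers. Dimension, index and degree thus distinguish $3\cdot7+2\cdot13+22=69$ families.

It remains to compute the last two rows of the display. The number of routes between two consecutive folds is $4$, $9$ or $15$ when the folds are separated by $0$, $1$ or $2$ straight switches. Each terminal switch of a path carries two more routes. For the four tracks we obtain $N=16,16,17,19$, while $\dim Z=8,7,7,7$. Since $Y$ is arithmetically Cohen-Macaulay, $h^0(-K_X)=N-(\dim Z-4)$. The last row follows from the Riemann-Roch formula $h^0(-K_X)=1+K_X^4/6+K_X^2c_2/12$.
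\end{proof}

Taking $m=n-1$ instead gives smooth Calabi-Yau manifolds of Picard number one, for every thin track with $n\leq7$. For example, $C(0,0,1)$ gives a Calabi-Yau threefold of degree $38$ in $\PP^{12}$.

\begin{cor}\label{cor:exp}
For each $n\geq4$, there are at least $2^{n/4-1}$ Fano $n$-folds $X$ with pairwise distinct degrees $(-K_X)^n$ that have Gorenstein canonical singularities, are smooth in codimension six, and satisfy $\Cl(X)=\ZZ K_X$.
\end{cor}
\begin{proof}
By Theorem \ref{thm:main} with $m=n$, it suffices to bound from below the number $\delta$ of degrees of paths with $n$ switches. The matrices
\[
G=A_0^2=\begin{pmatrix}3&4\\2&3\end{pmatrix},\qquad G'=A_1=\begin{pmatrix}3&6\\2&3\end{pmatrix}
\]
each account for two switches. Write $n=3+2k+\epsilon$ with $\epsilon\in\{0,1\}$, and set $u=A_0^\epsilon(1,1)^{\mathrm{tr}}$.

Both matrices are invertible. The matrix $G$ sends positive vectors to vectors $(x,y)$ with $x/y<3/2$, while $G'$ sends them to vectors with $x/y>3/2$. The $2^k$ vectors $Wu$, where $W$ is a word of length $k$ in $G$ and $G'$, are therefore distinct.

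The row vectors $(1,1)G=(5,7)$ and $(1,1)G'=(5,9)$ are independent, so $Wu$ is determined by the two numbers $(1,1)GWu$ and $(1,1)G'Wu$. By Proposition \ref{prop:degree}, both are degrees of paths with $n$ switches. Hence $\delta^2\geq2^k\geq2^{(n-4)/2}$.
\end{proof}

\end{document}
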